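\documentclass{amsart}
\usepackage{mathptmx}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\def\fpt{\mathrm{fpt}}
\def\lct{\mathrm{lct}}
\def\ord{\mathrm{ord}}
\def\ge{\geqslant}
\def\le{\leqslant}
\def\del{\partial}
\def\to{\longrightarrow}
\def\frakm{\mathfrak{m}}
\def\frakp{\mathfrak{p}}
\def\frakq{\mathfrak{q}}
\def\AA{\mathbf{A}}
\def\CC{\mathbf{C}}
\def\FF{\mathbf{F}}
\def\PP{\mathbf{P}}
\def\QQ{\mathbf{Q}}
\def\ZZ{\mathbf{Z}}
\def\Qbar{\overline{\mathbf{Q}}}
\def\calE{\mathcal{E}}
\def\calH{\mathcal{H}}
\def\calO{\mathcal{O}}
\def\calX{\mathcal{X}}
\def\calY{\mathcal{Y}}
\def\Fil{\mathrm{Fil}}
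\def\Frob{\mathrm{Frob}}
\def\conj{\mathrm{conj}}
\def\dR{\mathrm{dR}}
\def\R{\mathrm{R}}

\begin{document}
\title{$F$-pure thresholds and ordinary primes at points of small height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $F$-pure threshold equals the log canonical threshold at infinitely many primes for a dense set of polynomials over $\Qbar$ with any prescribed monomials, including a dense set of Calabi-Yau hypersurfaces in each dimension. The same method shows that in a generically ordinary family of smooth projective varieties over the line, all but finitely many fibres of small height have infinitely many primes of ordinary reduction.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a polynomial over a number field $K$ that vanishes at the origin. A conjecture of Musta\c t\u a, Takagi, and Watanabe~\cite[Conjecture~3.6]{MTW} predicts that
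\begin{equation}
\label{eqn:conj}
\fpt(f\bmod\frakp)\ =\ \lct(f)\qquad\text{ for infinitely many primes $\frakp$ of $K$.}
\end{equation}
For a smooth Calabi-Yau hypersurface, Bhatt and Singh~\cite{BS} expressed the difference between the two thresholds through the order of vanishing of the Hasse invariant. In that case~\eqref{eqn:conj} says that the Hasse invariant is nonzero at infinitely many primes. We prove this for the members of small height in a pencil, in every dimension.

Write $h$ for the absolute logarithmic Weil height. Given $K$ and $b\in\Qbar$, set
\[
\delta(b)\ :=\ h(b)+\frac{\log 2k}{k}\,,\qquad\text{ where }k=[K(b):K]\,.
\]
We say that a statement holds \emph{for all small $b$} if, for some $\epsilon>0$, it holds for all but finitely many $b\in\Qbar$ with $h(b)<\epsilon$. It then holds for all but finitely many roots of unity, and for $2^{1/k}$ with $k$ large. By Northcott's theorem, each inequality $\delta(b)<\eta$ with $\eta>0$ holds for all small $b$. Densities always refer to sets of rational primes.

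\begin{theorem}
\label{thm:CY}
Let $f$ be a form of degree $n+1$ in $K[x_0,\dots,x_n]$, and set $f_b=x_0\cdots x_n+bf$. There is a constant $C$ with the following property: for each $b\in\Qbar$, every prime $p$ outside a set of upper density at most $C\delta(b)$ lies under a prime $\frakq$ of $K(b)$ such that
\[
\fpt(f_b\bmod\frakq)\ =\ 1\,.
\]
In particular, $f_b$ satisfies~\eqref{eqn:conj} for all small $b$.
\end{theorem}

For instance, the conjecture holds for the Dwork quintic $x_0\cdots x_4+\zeta(x_0^5+\dots+x_4^5)$ for all but finitely many roots of unity $\zeta$. There is a version for arbitrary polynomials:

\begin{theorem}
\label{thm:support}
Let $V$ be the $\Qbar$-span of a nonempty finite set of nonconstant monomials. There exists $g\in V$ such that, for every $f\in V$, the polynomial $f+bg$ satisfies~\eqref{eqn:conj} for all small~$b$. Hence the elements of $V$ that satisfy~\eqref{eqn:conj} are dense in $V\otimes\CC$ in the Euclidean topology.
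\end{theorem}

Musta\c t\u a and Srinivas~\cite{MS} traced such questions back to the expectation that a smooth projective variety over a number field has infinitely many ordinary primes; for abelian varieties this is part of a conjecture attributed to Serre. Our method applies here as well, with ordinarity taken in the strong sense of Bloch and Kato~\cite[Definition~7.2]{BK}.

\begin{theorem}
\label{thm:ordinary}
Let $\calX\to U$ be a smooth projective morphism, with $U$ a dense open subset of~$\AA^1_K$. Let $P$ be the set of primes $p$ such that the geometric generic fibre of $\calX\bmod\frakp$ is ordinary for some $\frakp$ over $p$. There is a constant $C$ with the following property: for each $b\in U(\Qbar)$, every $p\in P$ outside a set of upper density at most $C\delta(b)$ lies under a prime of $K(b)$ at which the fibre $X_b$ has ordinary reduction.

In particular, if $P$ has positive upper density, then $X_b$ has infinitely many ordinary primes for all small $b$.
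\end{theorem}

\begin{corollary}
\label{cor:intro}
The following have infinitely many primes of ordinary reduction:
\begin{enumerate}[\quad\rm(1)]
\item the hypersurface $x_0^d+\dots+x_n^d+bf=0$, for any form $f$ of degree $d$ over $\Qbar$, any $n\ge2$, and all small $b$;
\item the members of a dense set of $\Qbar$-points of the moduli space of curves of genus $g$, for each $g\ge2$;
\item for each $g\ge 2$, infinitely many Jacobians of dimension $g$ over number fields with geometric endomorphism ring $\ZZ$.
\end{enumerate}
\end{corollary}

Hern\'andez~\cite{Hernandez} proved~\eqref{eqn:conj}, suitably interpreted, when the coefficients of $f$ are algebraically independent, and also when its monomials satisfy a uniqueness condition that fails for a general form. Likewise, a hypersurface with generic coefficients is ordinary by~\cite{Illusie:ordinary}; for recent work on generic fibres of families of curves, see~\cite{Zhu}. These arguments do not reach a fixed member over a number field, since the non-ordinary locus moves with $p$ and its degree grows linearly in $p$.

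Over number fields, the standard approach compares the divisibility of a Frobenius trace with the Weil bound. It handles elliptic curves, abelian surfaces~\cite{Ogus}, K3 surfaces~\cite{BZ}, and some abelian varieties with small monodromy group~\cite{Fite, Pink}; see~\cite{CL} for a recent account, and~\cite{FT} for consequences for log canonical singularities. We know of no earlier result giving~\eqref{eqn:conj} for a Zariski dense set of quintic threefolds over $\Qbar$. Nor do we know an earlier example of an abelian variety of dimension $g\ge3$, with Galois image open in $\mathrm{GSp}_{2g}$, that was shown to have infinitely many ordinary primes. For odd $g$, the Jacobians in~(3) are such examples.

The proofs rest on Theorem~\ref{thm:main}, which concerns polynomial solutions modulo $p$ of a fixed differential equation. That the Hasse invariant is such a solution goes back to Igusa~\cite{Igusa}. We construct one auxiliary operator in characteristic zero, and show that each prime at which the Hasse invariant vanishes on all conjugates of $b$ divides a certain nonzero determinant. The ingredients have classical sources. Modulo $p$ the argument is Stepanov's method, which Heath-Brown~\cite{HB} applied to the truncated logarithm. The use of Siegel's lemma at the conjugates of a point of small height follows Dobrowolski~\cite{Dobrowolski}. The zero estimate is a form of Shidlovskii's lemma, and the summation over primes is in the spirit of the Chudnovskys~\cite{CC}. A nonvanishing theorem of a similar flavour, for Fermat quotients and Bernoulli numbers, appears in the recent preprint~\cite{Wieferich}; it is not used here.

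We do not prove the conjectures in full. The constant $C$ depends on the family, and the results have content only when $b$ has large degree; in particular they say nothing about a given polynomial over $\QQ$. The primes $\frakq$ may have large residue degree, so we do not obtain a set of positive density among the primes of $K(b)$.

\section{Preliminary results}

Throughout, $K$ is a number field with ring of integers $\calO_K$, and $\FF_\frakp$ is the residue field at a prime~$\frakp$. Absolute values $|\cdot|_\nu$ on $K$ are normalized so that the product formula holds, and so that
\[
h(v)\ =\ \sum_\nu\log|v|_\nu\,,\qquad\text{ where }\ |v|_\nu=\max_i|v_i|_\nu\,,
\]
is the absolute projective height of a nonzero vector $v$. Linear forms, polynomials, and vectors of polynomials are measured through their coefficients.

We need the relative Siegel lemma of Bombieri and Vaaler~\cite[Theorem~2.9.19]{BG}, in the following form.

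\begin{lemma}
\label{lemma:siegel}
Let $K'/K$ be an extension of degree $k$. Consider $M$ linear forms over $K'$ in $R$ variables, where $R>kM$, each zero or of height at most $H$. Then they have a common zero $0\ne v\in K^R$ with
\[
h(v)\ \le\ c_K+\frac{kM}{R-kM}\Big(H+\frac12\log R\Big)\,,
\]
where $c_K$ depends only on $K$.
\end{lemma}

Set $\del=d/dt$, and let $L=T\del^\rho+\cdots$ be an operator of order $\rho\ge1$ with coefficients in~$\calO_K[t]$. If $Ly=0$, the column vector $Y=(y,y',\dots,y^{(\rho-1)})$ satisfies $Y'=GY$, where $G$ is the companion matrix; note that $TG$ has entries in $\calO_K[t]$. Define matrices $G_a$ by
\[
G_0=1\,,\qquad G_{a+1}=G_a'+G_aG\,,
\]
so that $Y^{(a)}=G_aY$. If $\beta\in\Qbar$ and $T(\beta)\ne0$, then
\[
\Phi_\beta\ :=\ \sum_{a\ge0}\frac{G_a(\beta)}{a!}(t-\beta)^a
\]
is the fundamental matrix of solutions with $\Phi_\beta(\beta)=1$.

Let $e$ bound the degrees of $T$ and of the entries of $TG$. The matrices $B_a=T^aG_a$ satisfy
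\[
B_{a+1}\ =\ TB_a'-aT'B_a+B_a\,TG\,.
\]
Hence $B_a$ has entries in $\calO_K[t]$ of degree at most $ae$. Write $\|\cdot\|$ for the sum of the absolute values of all coefficients, under any embedding of $K$ in $\CC$. The recursion gives $\|B_{a+1}\|\le(2ae\|T\|+\|TG\|)\,\|B_a\|$, and so
\begin{equation}
\label{eqn:arch}
\|B_a/a!\|\ \le\ C_0^{a+1}
\end{equation}
for some constant $C_0$.

\begin{definition}
The operator $L$ is a \emph{$G$-operator} if it satisfies Galochkin's condition: there are positive integers $q_N$ with $\log q_N=O(N)$, such that $q_NB_a/a!$ has entries in $\calO_K[t]$ for all~$a\le N$.
\end{definition}

\begin{theorem}
\label{thm:Gop}
{\rm(1)} Every $G$-operator is Fuchsian.

{\rm(2)} Let $Z$ be a smooth variety over $K(t)$, not necessarily proper or connected. Each class in $H^i_\dR(Z/K(t))$ is annihilated, via the Gauss-Manin connection, by a $G$-operator.
\end{theorem}

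Part (1) is due to Katz and Bombieri; see~\cite[Chapter~IV]{Andre}. For (2), the Gauss-Manin connection is a $G$-connection by~\cite[Chapter~V, Appendix]{Andre} in the proper case, and by the main theorem of~\cite{AB} in general. This property is equivalent to Galochkin's condition, does not depend on a basis, and passes to the submodule generated by a class~\cite[Chapter~IV]{Andre}.

\section{Polynomial solutions modulo $p$}

The next theorem is the source of all our results.

\begin{theorem}
\label{thm:main}
Let $L$ be a $G$-operator over $K$, let $c\ge1$, and let $P$ be a set of primes. Suppose that for each $p\in P$ we are given a prime $\frakp$ of $K$ over $p$, and a nonzero polynomial $y_p\in\FF_\frakp[t]$ with
\[
Ly_p=0\qquad\text{ and }\qquad\deg y_p\le cp\,.
\]
For $b\in\Qbar$, let $P_b$ be the set of $p\in P$ such that $y_p(b\bmod\frakq)=0$ for every prime $\frakq$ of $K(b)$ over~$\frakp$. Then $P_b$ has upper density at most $C\delta(b)$, where $C$ depends only on $K$, $L$, and $c$.
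\end{theorem}

Since $\delta(b)\ge(\log2)/k$, we may enlarge $C$ so that the assertion is vacuous for $k$ below any given bound. For the same reason, finitely many $b$ may be ignored here and in the applications. We assume from now on that $k>\deg T$, so that $T(b)\ne0$. Let $Q\in K[t]$ be the monic minimal polynomial of $b$. For an integer $N\ge1$, set
\[
m\ :=\ \Big\lfloor\Big(1-\frac{1}{2\rho}\Big)kN\Big\rfloor\,.
\]
The constants $C_1,C_2,\dots$ below depend only on $K$ and $L$.

\begin{lemma}
\label{lemma:auxiliary}
There is a nonzero row vector $v\in K[t]^\rho$, with entries of degree at most $m$, such that
\[
h(v)\ \le\ C_1kN\delta(b)\,,
\]
and such that for each root $\beta$ of $Q$, the last $\rho-1$ entries of $v\Phi_\beta$ are divisible by $(t-\beta)^N$.
\end{lemma}

Note that the last $\rho-1$ columns of $\Phi_\beta$ correspond to the solutions $y$ of $L$ with $y(\beta)=0$.

\begin{proof}
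By Galois conjugation, it suffices to impose the conditions at $\beta=b$. They amount to $M=(\rho-1)N$ linear equations over $K(b)$ in the $R=\rho(m+1)$ coefficients of $v$. Since $R>(\rho-\frac12)kN$, we have
\[
\frac{kM}{R-kM}\ \le\ 2\rho\,.
\]
Each coefficient of an equation is an entry of a matrix
\[
\sum_{r=0}^{\min(a,i)}\binom{i}{r}b^{i-r}\,\frac{G_{a-r}(b)}{(a-r)!}\,,\qquad\text{ where $i\le m$ and $a<N$.}
\]
After multiplication by $q_NT(b)^N$, these entries become values at $b$ of polynomials in $\calO_K[t]$ of degree at most $m+eN$. Using~\eqref{eqn:arch} and the estimate
\[
\sum_{r<N}\binom{i}{r}\ \le\ k^N\sum_{r<N}\frac{N^r}{r!}\ \le\ (3k)^N\,,
\]
these polynomials have norm at most $(C_2k)^N$ under each complex embedding. Thus each nonzero equation has height at most
\[
(m+eN)\,h(b)+N\log(C_2k)\ \le\ C_3kN\delta(b)\,.
\]
Both $c_K$ and $\log R$ are bounded by constant multiples of $N\log2k$, so Lemma~\ref{lemma:siegel} completes the proof.
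\end{proof}

Given such a vector $v$, define polynomial row vectors $v_j$ by
\[
v_0=v\,,\qquad v_{j+1}=T(v_j'+v_jG)\,,
\]
so that $v_{j+1}Y=T\,(v_jY)'$ for each solution $Y$. Let $\Delta\in K[t]$ be the determinant of the matrix with rows $v_0,\dots,v_{\rho-1}$.

\begin{lemma}
\label{lemma:zero}
There is a constant $k_0$, depending only on $L$, such that $\Delta\ne0$ whenever $k>k_0$.
\end{lemma}

\begin{proof}
Set $D=K(t)[\del]$. Identify $K(t)^\rho$ with $D/DL$ by sending $(u_0,\dots,u_{\rho-1})$ to $\sum u_j\del^j$, and let $A$ be the operator corresponding to $v$. Then $v_j$ corresponds to $(T\del)^jA$. Suppose $\Delta=0$. Then $A$ generates a proper submodule of $D/DL$, so $A$ and $L$ have a common right factor
\[
L_1\ =\ \del^s+u\,\del^{s-1}+\cdots\ \in\ D\,,\qquad\text{ with }s\ge1\,.
\]
Let $\beta$ be a point with $T(\beta)\ne0$. The solutions of $L$ in $\Qbar[[t-\beta]]$ form a space of dimension~$\rho$, which $L_1$ maps into the solutions of an operator of order $\rho-s$. So $L_1$ has $s$ independent solutions in $\Qbar[[t-\beta]]$. Their Wronskian $W$ satisfies $W'/W=-u$, and hence the residue of $-u\,dt$ at $\beta$ is the nonnegative integer $\ord_\beta W$.

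Now let $\beta$ be a root of $Q$. We claim that all solutions of $L_1$ vanish at $\beta$. Otherwise choose one, say $y_1$, that does not. Each solution $y$ of $L$ is the sum of a multiple of $y_1$ and a solution that vanishes at $\beta$. As $Ay_1=0$, the defining property of $v$ shows that $Ay$ is divisible by~$(t-\beta)^N$. Thus all entries of $v\Phi_\beta$ are divisible by $(t-\beta)^N$, and the same holds for $v$ since $\Phi_\beta$ is invertible. But $v$ has coefficients in $K$, so $Q^N$ divides $v$. This contradicts $m<kN$, and proves the claim.

It follows that the residues of $-u\,dt$ at the finite points with $T\ne0$ add up to an integer that is at least $k$. As $L$ is Fuchsian, so is its right factor $L_1$, and the exponents of $L_1$ at any point are among those of $L$. The residue of $-u\,dt$ at a zero of $T$, or at infinity, is determined by $s$ and the exponents of $L_1$ there. These residues therefore lie in a finite set that depends only on $L$, and the residue theorem bounds $k$.
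\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $b$ with $k>k_0$. After removing finitely many primes from~$P_b$, we may assume for each $p\in P_b$ that $Q$ is $\frakp$-integral, and that its reduction is separable and coprime to $T$. The primes of $K(b)$ over $\frakp$ then correspond to the irreducible factors of $Q\bmod\frakp$, so $y_p$ vanishes at each of the $k$ roots of $Q\bmod\frakp$.

Let $\xi$ be a large real number, and take $N=\lfloor2c\rho\xi/k\rfloor+1$. Then
\begin{equation}
\label{eqn:degree}
m+c\xi\ <\ kN\,.
\end{equation}
Choose $v$ as in Lemma~\ref{lemma:auxiliary}. We claim that
\begin{equation}
\label{eqn:gain}
|\Delta|_\frakp\ \le\ p^{-1/[K:\QQ]}\ |v|_\frakp^\rho\qquad\text{ for each $p\in P_b$ with $N<p\le\xi$.}
\end{equation}
The claim is unchanged when $v$ is multiplied by a scalar, so assume that $|v|_\frakp=1$; we must show that $\Delta$ vanishes modulo $\frakp$. Fix a prime of $\Qbar$ over $\frakp$, and denote reduction by a bar.

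The vector $Y_p=(y_p,y_p',\dots,y_p^{(\rho-1)})$ is nonzero, has entries of degree at most $cp$, and satisfies $Y_p'=\overline{G}Y_p$. Let $\beta$ be a root of $Q$. Since $T(\beta)$ is a unit and $p>N$, the first $N$ coefficients of $\Phi_\beta$ are integral, and Taylor's formula gives
\[
Y_p(t)\ \equiv\ \overline{\Phi}_\beta(t)\,Y_p(\overline\beta)\quad\bmod(t-\overline\beta)^N\,.
\]
The first entry of $Y_p(\overline\beta)$ is zero. By the choice of $v$, the polynomial $\overline{v}Y_p$ thus vanishes to order at least $N$ at each of the $k$ distinct points $\overline\beta$. Its degree is less than $kN$ by~\eqref{eqn:degree}, so $\overline{v}Y_p=0$. Differentiating, we obtain $\overline{v}_jY_p=0$ for all $j$. As $Y_p\ne0$, the determinant $\overline\Delta$ is zero, which proves~\eqref{eqn:gain}.

At every finite place $\nu$ one has $|\Delta|_\nu\le|v|_\nu^\rho$, since $T$ and $TG$ have integral coefficients. At an archimedean place, the same holds up to a factor $(m+2)^{C_4}$. By Lemma~\ref{lemma:zero}, the polynomial $\Delta$ has a nonzero coefficient, and applying the product formula to it gives
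\[
\sum_{p\in P_b,\ N<p\le\xi}\log p\ \le\ [K:\QQ]\,\rho\,h(v)+C_5\log(m+2)\,.
\]
The primes $p\le N$ contribute at most $2N$, by Chebyshev's bound. Now let $\xi$ tend to infinity, with $b$ fixed. Since $kN/\xi$ tends to $2c\rho$, and $1/k\le\delta(b)/\log2$, Lemma~\ref{lemma:auxiliary} yields
\[
\limsup_{\xi\to\infty}\ \frac1\xi\sum_{p\in P_b,\ p\le\xi}\log p\ \le\ C_6\,c\,\delta(b)\,.
\]
By the prime number theorem, the left-hand side is the upper density of $P_b$.
\end{proof}

\begin{remark}
Neither term of $\delta(b)$ can be omitted. For $L=\del^2$ and $y_p=t^p-t$, and $b$ a root of unity of degree $k$ over $K=\QQ$, the set $P_b$ has density $1/k$. For the Hasse invariant of the Legendre family, each point $b$ with complex multiplication gives a set $P_b$ of density~$1/2$, and such points have unbounded degree.
\end{remark}

\section{The $F$-pure threshold}

Let $f$ be a nonzero polynomial in $\frakm=(x_0,\dots,x_n)$ over an $F$-finite field of characteristic~$p$. For $q$ a power of $p$, set $\frakm^{[q]}=(x_0^q,\dots,x_n^q)$, and let $\mu_f(q)$ be the least $r$ with $f^r\in\frakm^{[q]}$. Then $\fpt(f)$ is the limit of $\mu_f(q)/q$. If $\alpha\in(0,1]$ and $(p-1)\alpha$ is an integer, then
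\begin{equation}
\label{eqn:criterion}
\fpt(f)\ge\alpha\quad\text{ if and only if }\quad f^{(p-1)\alpha}\notin\frakm^{[p]}\,,
\end{equation}
see~\cite[Section~2]{Hernandez}. For $f$ over a number field, and $\lct(f)$ its log canonical threshold at the origin, one has
\begin{equation}
\label{eqn:upper}
\fpt(f\bmod\frakp)\ \le\ \lct(f)\qquad\text{ for all but finitely many }\frakp\,,
\end{equation}
see~\cite[Section~3]{MTW}.

Fix a nonzero polynomial $F\in K[t,x_0,\dots,x_n]$ with $F(t,0)=0$, a rational number $\alpha$ in $(0,1]$, and a rational vector $w\in[0,1]^{n+1}$. Let $d$ be a common denominator of $\alpha$ and the entries of~$w$. For $p\equiv1\bmod d$, let $H_p\in K[t]$ be the coefficient of $x^{(p-1)w}$ in $F^{(p-1)\alpha}$.

\begin{lemma}
\label{lemma:ode}
There is a $G$-operator $L$ such that $LH_p\equiv0\bmod\frakp$ for all large $p\equiv1\bmod d$, and all $\frakp$ over $p$.
\end{lemma}

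\begin{proof}
Consider the rings
\[
S=K(t)[x_0^{\pm1},\dots,x_n^{\pm1},1/F]\qquad\text{ and }\qquad S'=S[z]/(z^d-x^{dw}F^{-d\alpha})\,.
\]
Then $S'$ is finite \'etale over $S$. The derivations $\del$ and $\theta_i=x_i\,\del/\del x_i$ extend to $S'$, and preserve the decomposition $S'=\bigoplus_{j<d}Sz^j$. The top de~Rham cohomology of $S'$ over $K(t)$ is $S'/\sum\theta_iS'$, with the Gauss-Manin connection induced by $\del$. By Theorem~\ref{thm:Gop}, some $G$-operator $L$ annihilates the class of $z$. Projecting to $Sz$, and multiplying $L$ by a polynomial in $t$, we obtain an identity
\[
Lz\ =\ \sum_i\theta_i\big(g_iF^{-r}z\big)\,,\qquad\text{ with $r\ge0$ and }g_i\in K[t][x_0^{\pm1},\dots,x_n^{\pm1}]\,.
\]
After division by $z$, this is an identity of rational functions that involves $z$ only through its logarithmic derivatives. Modulo $\frakp$, the Laurent polynomial
\[
z_p\ =\ x^{-(p-1)w}F^{(p-1)\alpha}
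\]
has the same logarithmic derivatives as $z$. So, for large $p$, the identity holds modulo $\frakp$ with $z_p$ in place of $z$. Once $(p-1)\alpha\ge r$, each $g_iF^{-r}z_p$ is a Laurent polynomial in $x$, and hence the right-hand side has constant term zero. The constant term of $Lz_p$ is $LH_p$.
\end{proof}

\begin{theorem}
\label{thm:fpt}
Let $P$ be the set of primes $p\equiv1\bmod d$ such that $H_p$ is nonzero modulo some prime of $K$ over $p$. There is a constant $C$ such that, for each $b\in\Qbar$, every $p\in P$ outside a set of upper density at most $C\delta(b)$ lies under a prime $\frakq$ of $K(b)$ with
\[
\fpt\big(F(b,x)\bmod\frakq\big)\ \ge\ \alpha\,.
\]
In particular, if $P$ has positive upper density, then for all small $b$ this inequality holds for infinitely many $\frakq$.
\end{theorem}

\begin{proof}
The degree of $H_p$ is at most $p\deg_tF$. By Lemma~\ref{lemma:ode}, we may apply Theorem~\ref{thm:main} to the reductions of the $H_p$. If $H_p(b)$ is nonzero modulo $\frakq$, then the monomial $x^{(p-1)w}$ occurs in $F(b,x)^{(p-1)\alpha}\bmod\frakq$. This monomial is not in $\frakm^{[p]}$, so~\eqref{eqn:criterion} applies.
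\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CY}]
Take $F=x_0\cdots x_n+tf$, with $\alpha=1$ and $w=(1,\dots,1)$. Then $H_p(0)=1$ for every $p$, so $P$ contains all primes. Both thresholds are at most $1$, and the assertions follow from Theorem~\ref{thm:fpt} and~\eqref{eqn:upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
Let $x^{a_1},\dots,x^{a_s}$ be the given monomials. Let $\alpha$ be the maximum of $\sum\lambda_j$ on the rational polytope
\[
\lambda_j\ge0\,,\qquad\sum\lambda_j\le1\,,\qquad\sum\lambda_ja_j\le(1,\dots,1)\,.
\]
By Howald's formula~\cite{Howald}, $\alpha$ is the minimum of $1$ and the log canonical threshold of the ideal $(x^{a_1},\dots,x^{a_s})$. Hence each nonzero element of $V$ has log canonical threshold at most~$\alpha$.

Choose a rational point $\lambda$ attaining the maximum whose support $J$ is minimal. The vectors $a_j$ with $j\in J$ are affinely independent, since otherwise we could move $\lambda$ along an affine relation until one more coordinate vanishes. Set
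\[
g=\sum_{j\in J}x^{a_j}\qquad\text{ and }\qquad w=\sum_{j\in J}\lambda_ja_j\,,
\]
and let $d$ be a common denominator of the $\lambda_j$.

Given $f\in V$, take $F=f+tg$. For $p\equiv1\bmod d$, the coefficient of $t^{(p-1)\alpha}$ in $H_p$ is the coefficient of $x^{(p-1)w}$ in $g^{(p-1)\alpha}$. By affine independence, this equals
\[
\frac{((p-1)\alpha)!}{\prod_{j\in J}((p-1)\lambda_j)!}\,,
\]
which is prime to $p$. So $P$ has positive density. For all small $b$, Theorem~\ref{thm:fpt} and~\eqref{eqn:upper} give infinitely many $\frakq$ with
\[
\alpha\ \le\ \fpt(f+bg\bmod\frakq)\ \le\ \lct(f+bg)\ \le\ \alpha\,.
\]
For the density statement, apply this to $f-g$, and let $b$ run through roots of unity that tend to $1$ in $\CC$.
\end{proof}

The method is not confined to families whose threshold is determined by monomials. It transfers~\eqref{eqn:conj} from the generic member of a family to the small ones:

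\begin{corollary}
Regard $F$ as a polynomial over $K(t)$. Suppose that $\alpha=\lct(F)$ is computed by a divisor centred at the origin, as is the case if $F$ has an isolated singularity and $\alpha<1$. Suppose also that the primes $p$ with $(p-1)\alpha\in\ZZ$, and with $\fpt(F\bmod\frakp)=\alpha$ over $\FF_\frakp(t)$ for some $\frakp$ over $p$, have positive upper density. Then $F(b,x)$ satisfies~\eqref{eqn:conj} for all small~$b$.
\end{corollary}

\begin{proof}
Take $w=(1,\dots,1)$, and let $\frakp$ be a large prime as in the statement. By~\eqref{eqn:criterion}, we have $F^{(p-1)\alpha}\notin\frakm^{[p]}$ modulo $\frakp$. If $H_p$ were zero modulo $\frakp$, then $x_iF^{(p-1)\alpha}\notin\frakm^{[p]}$ for some~$i$. The pair with boundary $\alpha\operatorname{div}F+\frac1{p-1}\operatorname{div}x_i$ would then be $F$-pure at the origin, hence log canonical there~\cite[Theorem~3.3]{HW}. But the reduction of the given divisor has negative log discrepancy for this pair. So $H_p$ is nonzero modulo $\frakp$. Since $\lct(F(b,x))=\alpha$ for all but finitely many $b$, the result follows from Theorem~\ref{thm:fpt} and~\eqref{eqn:upper}.
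\end{proof}

\section{Ordinary reduction}

A smooth projective variety $Y$ over a perfect field of characteristic $p$ is \emph{ordinary} if $H^i(Y,B\Omega^j_Y)=0$ for all $i$ and $j$, where $B\Omega^j_Y$ is the sheaf of exact forms. For a curve, this means that its Jacobian is ordinary. Ordinarity is an open condition in smooth projective families~\cite[Section~1]{Illusie:ordinary}.

Suppose that the Hodge spectral sequence of $Y$ degenerates; the conjugate spectral sequence then degenerates as well. The exact sequences of complexes
\[
0\to\tau_{\le j-1}\Omega^\bullet_Y\oplus\Omega^{\ge j}_Y\to\Omega^\bullet_Y\to B\Omega^j_Y[1-j]\to0
\]
show that $Y$ is ordinary if and only if the maps
\begin{equation}
\label{eqn:opposite}
\Fil^j_H\,H^i_\dR(Y)\to H^i_\dR(Y)/\Fil^\conj_{j-1}
\end{equation}
are bijective for all $i$ and $j$. Here $\Fil_H^\bullet$ and $\Fil^\conj_\bullet$ are the Hodge and conjugate filtrations.

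\subsection*{The Hasse invariant}

We assemble the determinants of the maps~\eqref{eqn:opposite} into a single polynomial to which Theorem~\ref{thm:main} applies.

\begin{proposition}
\label{prop:hasse}
Let $\calX\to U$ be as in Theorem~\ref{thm:ordinary}. After shrinking $U$, there are a $G$-operator $L$, a constant $c$, and, for all but finitely many $\frakp$, polynomials $y_\frakp\in\FF_\frakp[t]$ such that:
\begin{enumerate}[\quad\rm(1)]
\item $Ly_\frakp=0$ and $\deg y_\frakp\le cp$;
\item the fibre of $\calX\bmod\frakp$ over a geometric point of $U\bmod\frakp$ is ordinary if and only if $y_\frakp$ is nonzero at that point.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\calH^i$ be the relative de~Rham cohomology of $\calX$ over $U$, and let $r_{ij}$ be the rank of~$\Fil^j_H\calH^i$. Consider the line bundle and the bundle with connection
\[
\Lambda\ =\ \bigotimes_{1\le j\le i}\det\Fil_H^j\calH^i\quad\subseteq\quad\calE\ =\ \bigotimes_{1\le j\le i}\textstyle\bigwedge^{r_{ij}}\calH^i\,,
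\]
and fix a generator $\omega$ of $\Lambda$ on $U$. By the K\"unneth formula, $\calE$ embeds horizontally in the de~Rham cohomology of a fibre power of $\calX$. So there is a $G$-operator $L$ with $L\omega=0$, by Theorem~\ref{thm:Gop}.

Spread these data out over a localization of $\calO_K$, so that the Hodge cohomology sheaves are locally free and the Hodge spectral sequence degenerates. Modulo $\frakp$, the conjugate filtration is then horizontal, and is compatible with base change. The Cartier isomorphism identifies its graded pieces with the Frobenius pullbacks of the Hodge graded pieces, equipped with their canonical connections; see~\cite[Sections~2.3 and~3.2]{Katz}. Taking determinants of the quotients $\calH^i/\Fil^\conj_{j-1}$ gives a horizontal map
\[
\calE\to\Frob^*\Lambda\,.
\]
Write the image of $\omega$ as $y\cdot\Frob^*\omega$. Since $\Frob^*\omega$ is horizontal, we have $Ly=0$. Moreover, $y$ is the product of the determinants of the maps~\eqref{eqn:opposite}, so it has property (2).

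It remains to bound the poles of $y$. By semistable reduction~\cite{KKMS}, after shrinking $U$ there is a finite cover $B\to\PP^1_K$, with $B$ a smooth projective curve, over which the pullback of $\calX$ extends to a projective semistable family $\pi\colon\calY\to B$. The sheaves $\R^a\pi_*\Omega^j_{\calY/B}(\log)$ are locally free, and the logarithmic Hodge spectral sequence degenerates~\cite{Steenbrink}. Thus the pullback of $\Lambda$ extends to a line bundle $\overline\Lambda$ on $B$, and all of this persists modulo almost all $\frakp$.

The logarithmic Cartier isomorphism~\cite[Section~1]{Illusie:log} shows that the conjugate spectral sequence of $\calY\bmod\frakp$ has terms $\Frob^*\R^a\pi_*\Omega^j_{\calY/B}(\log)$. These are locally free, and the sequence degenerates generically, so it degenerates. The map $\Lambda\to\Frob^*\Lambda$ therefore extends to a map $\overline\Lambda\to\overline\Lambda{}^{\,p}$ on $B\bmod\frakp$. In other words, $y\,\omega^{p-1}$ is a regular section of $\overline\Lambda{}^{\,p-1}$.

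Let $c_1$ be the degree of the divisor of zeros of $\omega$, viewed as a rational section of $\overline\Lambda$ in characteristic zero. For almost all $\frakp$, the poles of $y$ on $\PP^1$ then have order at most $c_1p$. Choose $T_1\in\calO_K[t]$ with $U=\{T_1\ne0\}$, and set $y_\frakp=T_1^{c_1p}y$. This is a polynomial of degree at most $c_1p(1+\deg T_1)$. Since $p$-th powers are constants for $\del$, it is annihilated by $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ordinary}]
Shrinking $U$ removes only finitely many $b$. For almost all $p\in P$, Proposition~\ref{prop:hasse} provides a prime $\frakp$ over $p$ with $y_\frakp\ne0$. Apply Theorem~\ref{thm:main} to these polynomials. For fixed $b$, the point $b\bmod\frakq$ lies in $U$ for almost all $\frakq$, and $X_b$ then has ordinary reduction at $\frakq$ whenever $y_\frakp(b\bmod\frakq)\ne0$.
\end{proof}

\subsection*{Dense sets of fibres}

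Call a smooth projective variety over $\Qbar$ \emph{often ordinary} if the rational primes that lie under a prime of ordinary reduction have positive upper density. This does not depend on the choice of a model over a number field.

\begin{theorem}
\label{thm:dense}
Let $\calX\to S$ be a smooth projective morphism over an irreducible $\Qbar$-variety~$S$. If the fibre over one point of $S(\Qbar)$ is often ordinary, then the points of $S(\Qbar)$ with often ordinary fibre are dense in $S(\CC)$ in the Euclidean topology.
\end{theorem}

\begin{proof}
We may assume that $\dim S>0$. Let $s$ be the given point, and let $s'$ be any point of~$S(\Qbar)$. Choose a smooth connected curve $B$, with a map to $S$ whose image contains $s$ and~$s'$. Choose also a nonconstant rational function $\varphi$ on $B$ that takes the value $1$ at a point over~$s'$. Take $K$ large enough that all of these are defined over $K$.

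Let $U\subseteq\AA^1_K$ be a dense open set over which $\varphi$ is finite \'etale. The pullback of $\calX$ to $\varphi^{-1}(U)$ is smooth and projective over $U$, and its fibre over $b$ is the disjoint union of the fibres over the points of $\varphi^{-1}(b)$. For almost all $\frakp$, the curve $B\bmod\frakp$ is geometrically irreducible. If $X_s$ has ordinary reduction at such a prime, then the generic fibre over $B\bmod\frakp$ is ordinary, by openness. So the set $P$ of Theorem~\ref{thm:ordinary} has positive upper density.

Consequently, for all but finitely many roots of unity $b$, the fibres over all points of $\varphi^{-1}(b)$ are often ordinary. Since $\varphi$ is an open map, the images of these points in $S$ come arbitrarily close to $s'$. Finally, $S(\Qbar)$ is dense in $S(\CC)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intro}\,(1) and (2)]
The Fermat hypersurface of degree $d$ is ordinary when $p\equiv1\bmod d$. We recall the reason. Each of its de~Rham cohomology groups is a sum of distinct characters of $\mu_d^{n+1}$. The Cartier isomorphism raises characters to the $p$-th power, so it fixes them. Thus corresponding graded pieces of the Hodge and conjugate filtrations contain the same characters, and the maps~\eqref{eqn:opposite} are bijective. Assertion (1) now follows from Theorem~\ref{thm:ordinary}, by openness of ordinarity.

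The curve $y^2=x^{2g+1}-x$ is dominated by the Fermat curve of degree $4g$, so it is ordinary for $p\equiv1\bmod4g$. For (2), apply Theorem~\ref{thm:dense} to the universal curve over the irreducible variety of smooth tricanonically embedded curves of genus $g$.
\end{proof}

\section{Hyperelliptic curves}

The fibres of small height need not have any extra symmetry. The following explicit family proves Corollary~\ref{cor:intro}\,(3).

\begin{theorem}
For each $g\ge2$, there is a prime number $a$ such that for all large primes $k$, the Jacobian of
\[
y^2\ =\ x^{2g+1}-x-a^{1/k}
\]
has geometric endomorphism ring $\ZZ$, and has infinitely many primes of ordinary reduction.
\end{theorem}

\begin{proof}
Set $n=2g+1$. The polynomial $x^n-x-1$ has Galois group $S_n$ over $\QQ$, by~\cite{Osada}. For each conjugacy class of $S_n$, choose a prime $\ell$, not dividing the discriminant, whose Frobenius lies in that class. Let $a$ be a prime that is congruent to $1$ modulo each of these $\ell$, and set $b=a^{1/k}$.

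If $k$ is a prime different from each $\ell$, then $1$ is a simple root of the irreducible polynomial $t^k-a$ modulo $\ell$. So $\QQ(b)$ has a prime of degree one over $\ell$ at which $b\equiv1$. The Galois group of $x^n-x-b$ over $\QQ(b)$ thus meets every conjugacy class of $S_n$, and hence equals~$S_n$. By Zarhin's theorem~\cite{Zarhin}, the Jacobian has geometric endomorphism ring $\ZZ$.

The family $y^2=x^n-x-t$ has an ordinary fibre at $t=0$ for each $p\equiv1\bmod4g$. Since $h(b)=(\log a)/k$, Theorem~\ref{thm:ordinary} applies for all large $k$.
\end{proof}

\begin{remark}
When $g$ is odd, a theorem of Serre~\cite{Serre} shows that the $\ell$-adic Galois representations of these Jacobians have open image in $\mathrm{GSp}_{2g}(\ZZ_\ell)$.
\end{remark}

\end{document}
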